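\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}
\renewcommand{\theconj}{\Alph{conj}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title[Rational points in two families of curves]{Almost all curves in two classical families have only trivial rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G30, 11D45, 11G50, 14G05}

\begin{document}

\begin{abstract}
Almost every member of a family of curves of genus at least two is expected to have only the obvious rational points. We prove this unconditionally, with a power saving, for Jacobi's bielliptic curves of genus two and for the curves of genus five which govern five squares in an arithmetic progression.
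\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rational points in families of curves}

Let $U$ be a non-empty open subset of $\mathbb{A}^n_{\Q}$ and let $C\to U$ be a smooth projective family of geometrically connected curves of genus at least $2$. By Faltings's theorem, $C_a(\Q)$ is finite for each $a\in U(\Q)$. We call a point of $C_a(\Q)$ \emph{trivial} if it is the specialization of a $\Q(U)$-point of the generic fibre. The following expectation is folklore.

\begin{conj}\label{ConjA}
For all $a\in U(\Q)\cap\Z^n$ outside a set of density zero, every rational point of $C_a$ is trivial.
\end{conj}

We refer to Poonen and Voloch \cite{PV} for the case of plane curves, and to Poonen and Stoll \cite{PS} for hyperelliptic curves. For quadratic twists there is a quantitative prediction, due to Granville \cite{Gr}. Let $F\in\Z[x]$ be separable of degree $2g+1$ or $2g+2$, with $g\geq2$. Let $\mathcal{T}_F(X)$ be the number of squarefree $d$ with $|d|\leq X$ such that $dy^2=F(x)$ has a rational solution with $y\neq0$.

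\begin{conj}\label{ConjB}
There is a constant $\kappa_F>0$ such that $\mathcal{T}_F(X)\sim\kappa_FX^{1/(g+1)}$.
\end{conj}

The basic obstacle to both conjectures is that no usable bound is known for the heights of the rational points of $C_a$. Their number can be bounded in terms of the rank of the Jacobian (see \cite{DGH}), but such a bound allows every curve of the family to carry one enormous point.

\subsection{Two classical families}

Our first family goes back to Legendre and Jacobi. For distinct integers $s,t\notin\{0,1\}$, let $C_{s,t}$ be the curve of genus $2$ given by
\begin{equation}\label{Jacobi}
y^2=(s-t)(w^2-1)(sw^2-t)\big((s-1)w^2-(t-1)\big).
\end{equation}
It has the trivial points $(w,y)=(\pm1,0)$. The moduli of these curves are Zariski dense in the surface of bielliptic curves of genus $2$.

For the second family, let $\mathbf{n}=(n_1,\dots,n_4)$ consist of distinct non-zero integers, and let $H_{\mathbf{n}}$ be the curve of genus $5$ given by
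\begin{equation}\label{Humbert}
1+n_ix=z_i^2\qquad(1\leq i\leq4).
\end{equation}
It has sixteen trivial points, those with $x=0$. It has another rational point exactly when some non-constant arithmetic progression has squares in the five positions $0,n_1,\dots,n_4$. Fermat already knew how to solve three such equations. Indeed, every non-symmetric set of four positions is occupied by squares in some non-constant progression. We refer to Gonz\'alez-Jim\'enez and Xarles \cite{GX} for this fact, and for the determination of $H_{\mathbf{n}}(\Q)$ in individual cases.

All these curves have rational points, so Conjecture \ref{ConjA} cannot be reached for them by exhibiting local obstructions.

\subsection{Results towards Conjectures \ref{ConjA} and \ref{ConjB}}

Poonen and Stoll \cite{PS} proved that a positive proportion of the hyperelliptic curves of odd degree and genus $g\geq3$ have a single rational point, and that this proportion tends to $1$ as $g\to\infty$. Related results are due to Bhargava \cite{Bh} and to Shankar and Wang \cite{SW}. None of these theorems gives density one in a fixed genus. In genus $2$, Alp\"oge \cite{Al} showed that curves with a marked Weierstrass point have boundedly many rational points on average.

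We prove Conjecture \ref{ConjA} for the families \eqref{Jacobi} and \eqref{Humbert}. To our knowledge it was open for both.

\begin{theorem}\label{ThmJacobi}
Let $\eps>0$. The number of pairs $(s,t)$ with $|s|,|t|\leq N$ such that $C_{s,t}$ has a rational point other than $(\pm1,0)$ is $O_\eps(N^{8/5+\eps})$.
\end{theorem}

Let $\mathcal{Q}(N)$ be the number of pairs $(\mathbf{n},x)$ with $\max|n_i|\leq N$ and $x\in\Q^\times$ for which \eqref{Humbert} is soluble in rationals $z_i$.

\begin{theorem}\label{ThmHumbert}
Let $\eps>0$. We have $\mathcal{Q}(N)\ll_\eps N^{3+\eps}$. Moreover, $\#H_{\mathbf{n}}(\Q)=16$ for all but $O_\eps(N^{3+\eps})$ of the $\mathbf{n}$ with $\max|n_i|\leq N$.
\end{theorem}

Treating each curve separately, as Bombieri, Granville and Pintz \cite{BGP} do, yields only $\mathcal{Q}(N)\ll N^{4+\eps}$. A progression of length $N$ containing $R\geq5$ non-zero squares contributes $\gg R^5$ to $\mathcal{Q}(N)$. Theorem \ref{ThmHumbert} therefore contains the bound $R\ll N^{3/5+\eps}$ of Bombieri and Zannier \cite{BZ1}.

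Turning to Conjecture \ref{ConjB}, Granville \cite{Gr} deduced $\mathcal{T}_F(X)\ll X^{1/(g-1)+\eps}$ from the $abc$ conjecture. For split polynomials, we recover this unconditionally when $g=3$ and improve on it when $g=2$.

\begin{theorem}\label{ThmTwists}
Let $\eps>0$. If all the roots of $F$ are rational, then
\[\mathcal{T}_F(X)\ll_{F,\eps}X^{2/(g+1)+\eps}.\]
\end{theorem}

We do not claim that these three exponents are optimal. In particular, we do not prove Conjecture \ref{ConjB}, and our method does not apply to the family of all hyperelliptic curves.

The three theorems follow from one estimate. For $T\geq16$, let $\F(T)$ be the set of separable cubic polynomials in $\Z[x]$ which have a rational root and whose coefficients are at most $T$ in absolute value. For $\V\subset\F(T)$, put
\[
\mathcal{N}(\V)=\#\{(f,x)\in\V\times\Q:\ f(x)\text{ and }f^*(x)\text{ are squares for some }f^*\in\V\setminus\{f\}\}.
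\]

\begin{theorem}\label{ThmMain}
Let $\eps>0$ and $\V\subset\F(T)$. Assume that the quotient of two distinct elements of $\V$ is never the square of a rational number. Then
\[\mathcal{N}(\V)\ll_\eps T^\eps\,\#\V.\]
\end{theorem}

To prove this, we regard the elliptic curves $y^2=f(x)$ as vertices and their common abscissae as edges. A graph with many more edges than vertices has short cycles. Cycles whose edges have very different heights are excluded by Dill's form \cite{Di} of Vojta's inequality \cite{Vo}. For edges of comparable heights, we show that a typical walk can be recovered from its endpoints, which plays the role of Mumford's gap principle \cite{Mu}. Janzer's theorem on rainbow cycles \cite{Ja} ties the two cases together.

\section{Preliminaries}

\subsection{Heights}

For $f\in\F(T)$, let $E_f\subset\PP^2$ be the elliptic curve $y^2=f(x)$, with invariant differential $\omega_f=dx/y$. We write $h$ for the absolute logarithmic Weil height on projective space and $\hat h$ for the canonical height on $E_f$ attached to $\OO(1)$. We put $\|P\|=\hat h(P)^{1/2}$. This extends to a Euclidean norm on $E_f(\Qb)\otimes\mathbb{R}$. With absolute implied constants, we have (see \cite{Si})
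\begin{equation}\label{heights}
\hat h(P)=h(P)+O(\log T)=\tfrac32h(x(P))+O(\log T)\qquad(P\in E_f(\Qb)).
\end{equation}
Call $P\in E_f(\Qb)$ \emph{special} if $x(P)$ is a root of some element of $\F(T)$. By \eqref{heights}, there is an absolute constant $C_0$ such that
\begin{equation}\label{special}
\hat h(P-P')\leq C_0\log T\quad\text{whenever $P,P'\in E_f(\Qb)$ are special.}
\end{equation}

The next lemma follows from \eqref{heights} and from Naccarato \cite[Theorem 1.1 and Lemma 3.1]{Na}. For curves with full rational $2$-torsion it is due to Bombieri and Zannier \cite{BZ2}.

\begin{lemma}\label{small}
Let $f\in\F(T)$. The rank of $E_f(\Q)$ is $O(\log T/\log\log T)$, and for all $A,\eps>0$ we have
\[\#\{P\in E_f(\Q):\hat h(P)\leq A\log T\}\ll_{A,\eps}T^\eps.\]
\end{lemma}

We embed $E_f\times E_{f^*}$ in $\PP^8$ by the Segre map, so that $h(P,Q)=h(P)+h(Q)$. Let $D\geq1$ be an integer and let $B\geq1$. An irreducible curve $X\subset\PP^8$ over $\Qb$ has \emph{type} $(D,B)$ if it has degree at most $D$ and contains infinitely many points of height at most $B$. We denote by $h(X)$ its height in the sense of \cite{BGS}.

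\begin{lemma}\label{type}
A curve $X$ of type $(D,B)$ satisfies $h(X)\ll_DB$. A point lying on two distinct curves of type $(D,B)$ has height $O_D(B)$.
\end{lemma}

\begin{proof}
Choose $D^2+1$ points of $X$ of height at most $B$. By B\'ezout's theorem, a form of degree $D$ vanishes on $X$ if and only if it vanishes at these points. By Cramer's rule, the space of such forms has a basis whose elements have height $O_D(B)$. These forms cut out $X$ as a set, because the hypersurfaces which are cones over $X$ already do and have degree at most $D$.

Thus the curve in the first assertion, and the point in the second, are irreducible components of the zero set of $O_D(1)$ forms of degree $D$ and height $O_D(B)$. The arithmetic B\'ezout theorem \cite{BGS} gives both bounds.
\end{proof}

Let $X\subset E_f\times E_{f^*}$ be an irreducible curve mapping onto both factors. Its \emph{slope} is the non-zero rational function $w_X=\omega_f/\omega_{f^*}$ on the normalization of $X$. We call $X$ \emph{curved} if $w_X$ is not constant. This property does not depend on the order of the factors.

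\subsection{Vojta's inequality along a cycle}

We need the following case of Dill's theorem \cite[Theorem 1.1]{Di}, which extends work of R\'emond \cite{Re} and Ange. It matters for us that the threshold for $h(\xi_i)$ involves the height of $X_i$ and not the heights of the other factors.

\begin{lemma}\label{Dill}
Given $m\geq2$ and $D,M\geq1$, there is $c\geq1$ with the following property. Let $X_1,\dots,X_m\subset\PP^8$ be irreducible curves over $\Qb$ of degree at most $D$. Let $X$ be their product and let $\xi=(\xi_1,\dots,\xi_m)\in X(\Qb)$. Let $a_1,\dots,a_m$ be positive integers, let $\mathcal{L}=\OO(2a_1,\dots,2a_m)|_X$, let $\M$ be a nef line bundle on $X$, and let $\delta\geq1$. Assume the following.
\begin{enumerate}
\item[(i)] There are $M$ sections generating $\mathcal{L}\otimes\M^{-1}$, and an injection $\mathcal{L}\otimes\M^{-1}\to\mathcal{L}$ which is an isomorphism near $\xi$ and sends these sections to forms $G_1,\dots,G_M$ of multidegree $(2a_1,\dots,2a_m)$. The coefficients of all these forms together have projective height at most $\delta\sum_ia_i$.
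\item[(ii)] For each $I\subset\{1,\dots,m\}$, the product $X_I=\prod_{i\in I}X_i\times\prod_{i\notin I}\{\xi_i\}$ satisfies $(\M^{\#I}\cdot X_I)\geq\prod_{i\in I}a_i$.
\item[(iii)] We have $\max(a_i/a_l,a_l/a_i)\geq c$ for $i\neq l$, and $h(\xi_i)\geq c(h(X_i)+\delta)$ for all $i$.
\end{enumerate}
Then
\begin{equation}\label{Vojta}
\sum_ia_ih(\xi_i)\leq c\Big(2\sum_ia_ih(\xi_i)-h\big(G_1(\xi):\dots:G_M(\xi)\big)\Big).
\end{equation}
\end{lemma}

We apply it to curves arranged in a cycle.

\begin{lemma}\label{cycle}
Given $m\geq2$ and $D\geq1$, there are $\eta_0>0$ and an integer $K\geq1$ such that no configuration of the following kind exists with $0<\eta\leq\eta_0$. For $i\in\Z/m\Z$ we have $E_i=E_{f_i}$ with $f_i\in\F(T)$, a positive integer $j_i$, a curved $X_i\subset E_i\times E_{i+1}$ of type $(D,D\eta^24^{j_i})$, and a point $\xi_i=(P_i,Q_{i+1})\in X_i(\Qb)$. These satisfy $|j_i-j_l|\geq K$ for $i\neq l$, and
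\begin{equation}\label{cyclehyp}
\log T\leq\eta^24^{j_i},\qquad\|P_i\|\geq2^{j_i-1},\qquad\|2^{-j_i}P_i-2^{-j_{i-1}}Q_i\|\leq\eta.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that such a configuration exists. Implied constants may depend on $m$ and $D$. Put $J=\max j_i$, $b_i=2^{J-j_i}$ and $a_i=b_i^2$. Let $p_i,q_i:X\to E_i$ be the projections through $X_i$ and through $X_{i-1}$ respectively. Define
\[\phi_i^\pm=b_ip_i\pm b_{i-1}q_i,\qquad\M^\pm=\bigotimes_i(\phi_i^\pm)^*\OO(1).\]
Since $\OO(1)$ is symmetric, the theorem of the cube gives $\M^+\otimes\M^-\simeq\mathcal{L}$. We check the hypotheses of Lemma \ref{Dill} for the nef bundle $\M=\M^-$.

(i) Consider the curve $y^2=c_3x^3+\dots+c_0$ over the ring obtained from $\Q[c_0,\dots,c_3]$ by inverting $c_3$ and the discriminant. This ring has trivial Picard group. Hence $[2]^*\OO(1)\simeq\OO(4)$, and the pull-back of $\OO(1,1)$ under $(P,Q)\mapsto(P+Q,P-Q)$ is $\OO(2,2)$. Sections of these bundles on a plane curve and on its square are given by forms. Clearing denominators and specializing, we obtain for each $E_i$ three quartic forms representing duplication, and nine forms $S^{(i)}_{\alpha\beta}$ of bidegree $(2,2)$ representing the Segre coordinates of $(P+Q,P-Q)$. Both systems are valid at every point and have integer coefficients of size $T^{O(1)}$.

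As $b_i$ is a power of $2$, we can iterate the first system. Multiplication by $b_i$ on any of our curves is thus represented by integral forms of degree $a_i$, in which the absolute values of the coefficients sum to at most $T^{O(a_i)}$.

Let $W_0,W_1,W_2$ be the coordinates on $\PP^2$, and choose $\beta_i$ with $W_{\beta_i}(\phi_i^-(\xi))\neq0$. Multiplication by $\bigotimes_i(\phi_i^-)^*W_{\beta_i}$ is an injection $\M^+\to\mathcal{L}$ which is an isomorphism near $\xi$. It sends the $M=3^m$ generating sections $\bigotimes_i(\phi_i^+)^*W_{\alpha_i}$ to the forms
\[G_{\alpha}=\prod_iS^{(i)}_{\alpha_i\beta_i}(b_ip_i,b_{i-1}q_i),\qquad\alpha\in\{0,1,2\}^m.\]
Each $G_\alpha$ has degree $2a_i$ in the coordinates of $p_i$ and degree $2a_i$ in those of $q_{i+1}$. It is therefore a form of degree $2a_i$ in the Segre coordinates of $X_i$. So (i) holds with $\delta\ll\log T$.

(ii) We may assume $I\neq\emptyset$. Let $\phi_I=(\phi_i^-)_{i\in I}:X_I\to\prod_{i\in I}E_i$. Each factor of $\M$ is nef, so $(\M^{\#I}\cdot X_I)\geq\deg\phi_I$. Let $\lambda_i$ and $\mu_i$ be the differentials on $X_i$ pulled back from $\omega_{f_i}$ and $\omega_{f_{i+1}}$. They vanish on $X_I$ when $i\notin I$. We have
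\[\phi_I^*\Big(\bigwedge_{i\in I}\omega_{f_i}\Big)=\bigwedge_{i\in I}(b_i\lambda_i-b_{i-1}\mu_{i-1}).\]
A non-zero term in the expansion involves each index of $I$ exactly once. If the factor indexed by $i$ contributes $\mu_{i-1}$, then $i-1\in I$ and the factor indexed by $i-1$ must contribute $\mu_{i-2}$, and so on around the cycle. The expansion thus equals $(\prod_{i\in I}b_i)\Omega_I$. Here $\Omega_I=\bigwedge_{i\in I}\lambda_i$ if $I$ is a proper subset, and otherwise
\[\Omega_I=\bigwedge_i\lambda_i\pm\bigwedge_i\mu_i=\Big(\prod_iw_{X_i}\pm1\Big)\bigwedge_i\mu_i.\]
In both cases $\Omega_I\neq0$, because the $X_i$ are curved. Integrating $\Omega_I\wedge\overline{\Omega}_I$ over $X_I(\mathbb{C})$, we see that $\deg\phi_I$ is $\prod_{i\in I}a_i$ times the degree of the map obtained by replacing every $b_i$ by $1$, and that the latter degree is a positive integer. This proves (ii).

(iii) Take $K$ with $4^K\geq c$. For small $\eta$, \eqref{heights} and \eqref{cyclehyp} give $h(\xi_i)\geq4^{j_i}/5$, while Lemma \ref{type} gives $h(X_i)+\delta\ll\eta^24^{j_i}$. So (iii) holds.

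The left-hand side of \eqref{Vojta} is at least $4^J/5$. The point $(G_\alpha(\xi))_\alpha$ has height $\sum_ih(\phi_i^+(\xi))$. By \eqref{heights}, the parallelogram law and \eqref{cyclehyp}, the bracket on the right-hand side of \eqref{Vojta} is
\[\sum_i\|b_iP_i-b_{i-1}Q_i\|^2+O\Big(\sum_ia_i\log T\Big)\ll\eta^24^J.\]
This is a contradiction for small $\eta$.
\end{proof}

\subsection{Walks}

An \emph{$\eta$-graph} is a finite graph, possibly with multiple edges, equipped with the following data. Each vertex $v$ carries a polynomial $f_v\in\F(T)$, and we write $E_v=E_{f_v}$. Each edge $e$ joining $u$ and $v$ carries a positive integer $j(e)$, its \emph{level}, and points $P_{e,u}\in E_u(\Q)$ and $P_{e,v}\in E_v(\Q)$. We impose four conditions, in which $e'$ is any other edge at $v$:
\begin{enumerate}
\item[(G1)] $f_u/f_v$ is not constant, and $x(P_{e,u})=x(P_{e,v})$;
\item[(G2)] $\log T\leq\eta^24^{j(e)}$ and $\|P_{e,v}\|\geq2^{j(e)-1}$;
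\item[(G3)] $\|2^{-j(e)}P_{e,v}-2^{-j(e')}P_{e',v}\|\leq\eta$;
\item[(G4)] $\hat h(P_{e,v}-P_{e',v})>C_0\log T$.
\end{enumerate}

In this subsection we fix a level $j$ and use only edges of that level. For each vertex $v$ meeting such an edge, let $Z_v$ be one of the points $P_{e,v}$, and put $R_{e,v}=P_{e,v}-Z_v$. By (G3) we have $\|R_{e,v}\|\leq\eta2^j$.

Let $\gamma=(v_0,e_1,v_1,\dots,e_l,v_l)$ be a walk of length $l\geq1$, with repetitions allowed. Let $Y_\gamma$ be the set of $(U_0,\dots,U_l)\in E_{v_0}\times\dots\times E_{v_l}$ such that
\begin{equation}\label{chain}
x(U_{i-1}+R_{e_i,v_{i-1}})=x(U_i+R_{e_i,v_i})\qquad(1\leq i\leq l).
\end{equation}
We denote by $x_i\in\PP^1$ the common value in \eqref{chain}. The fibres of each projection $Y_\gamma\to E_{v_i}$ have at most $2^l$ points. Since $Y_\gamma$ is locally defined by $l$ equations, each of its components is a curve mapping onto every $E_{v_i}$.

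By (G1), $Y_\gamma$ contains $(Z_{v_0},\dots,Z_{v_l})$. Choose a component $Y'_\gamma$ through this point, and let $X_\gamma$ be its image in $E_{v_0}\times E_{v_l}$. Invariant differentials are unchanged by translation, so on $Y'_\gamma$ we have
\begin{equation}\label{slope}
w_{X_\gamma}^2=\prod_{i=1}^l\frac{f_{v_i}(x_i)}{f_{v_{i-1}}(x_i)}.
\end{equation}
The $i$-th factor has neither a zero nor a pole where $x_i=\infty$.

We call $\gamma$ \emph{good} if there are no indices $1\leq i<r\leq l$ and no point of $Y_\gamma$ at which $x_i$ is a root of $f_{v_i}$ and $x_r$ is a root of $f_{v_{r-1}}$. Walks of length $1$ are good. A solution of \eqref{chain} along a subwalk extends to the whole walk, so subwalks of good walks are good.

The next lemma exploits the fact that isolated intersection points have small height, a principle familiar from the theory of unlikely intersections (compare \cite{Ha}).

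\begin{lemma}\label{walks}
Let $k\geq2$ and $c_k=9k2^k$. There is an integer $D_k$ such that the following holds when $\eta$ is small enough in terms of $k$.
\begin{enumerate}
\item[(i)] If $\gamma$ has length at most $k$, then $X_\gamma$ has type $(D_k,D_k\eta^24^j)$. If moreover $\gamma$ is good, then $X_\gamma$ is curved.
\item[(ii)] A good walk of length less than $k$ stays good when we append an edge at its last vertex, with at most $c_k$ exceptional edges.
\item[(iii)] At most $c_k^k$ good walks of length $k$ have given first and last vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Both projections of $X_\gamma$ have degree at most $2^k$, so $\deg X_\gamma\leq6\cdot2^k$. By \eqref{heights}, \eqref{chain} and (G2), every point of $Y_\gamma$ satisfies $\|U_i\|\leq\|U_{i-1}\|+O(\eta2^j)$. Letting $U_0$ run over the torsion points of $E_{v_0}$, we find infinitely many points of $X_\gamma$ of height $O_k(\eta^24^j)$. This gives the type.

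Suppose that $\gamma$ is good. By (G1), some root $\rho$ of $f_{v_1}$ is not a root of $f_{v_0}$. Choose a point of the normalization of $Y'_\gamma$ where $x_1=\rho$. There the first factor in \eqref{slope} vanishes, and by goodness no other factor has a pole. So $w_{X_\gamma}$ has a zero, and $X_\gamma$ is curved. We record slightly more. Let $\Sigma(X_\gamma)$ be the image in $E_{v_0}$ of the set of zeros of $w_{X_\gamma}$. Then
\begin{equation}\label{recover}
U+R_{e_1,v_0}\text{ is special for some }U\in\Sigma(X_\gamma).
\end{equation}

(ii) The number $x_i$ is a root of $f_{v_i}$ exactly when $U_i+R_{e_i,v_i}$ has order $2$. Hence there are at most $3k2^k$ points of $Y_\gamma$ at which this happens for some $i$. If appending $e$ destroys goodness, then $U_l+R_{e,v_l}$ has order $2$ at one of these points. This leaves at most $c_k$ values for $R_{e,v_l}$, and by (G4) each value belongs to at most one edge.

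(iii) Let $\gamma$ and $\gamma'$ be walks of length at most $k$ from $u$ to $v$. Both $X_\gamma$ and $X_{\gamma'}$ contain $(Z_u,Z_v)$, whose height is at least $4^j/5$ by (G2). For small $\eta$, part (i) and Lemma \ref{type} force $X_\gamma=X_{\gamma'}$. Thus $\Sigma(X_\gamma)$ depends only on $u$ and $v$. By \eqref{slope} and the count in (ii), it has at most $3k2^k$ elements.

For a given $U$, at most one edge $e$ at $u$ makes $U+R_{e,u}$ special, by \eqref{special} and (G4). So \eqref{recover} leaves at most $c_k$ choices for the first edge of a good walk from $u$ to $v$ of length at most $k$. The rest of the walk is again good, and we conclude by induction on the length.
\end{proof}

\subsection{Combinatorial lemmas}

An edge-colouring is \emph{proper} if edges sharing a vertex have different colours. A cycle is \emph{rainbow} if all its edges have different colours. The following result is due to Janzer \cite{Ja}.

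\begin{lemma}\label{rainbow}
Let $k\geq2$. A properly edge-coloured simple graph with $V$ vertices and no rainbow cycle of length $2k$ has $O_k(V^{1+1/k})$ edges.
\end{lemma}

We also use a form of the classical edge-isoperimetric inequality for the cube.

\begin{lemma}\label{primes}
Let $\mathcal{B}\subset\Q^\times$ have $b\geq1$ elements. There are at most $b\log_2b$ pairs $(z,p)$ with $p$ prime and $z,pz\in\mathcal{B}$.
\end{lemma}

\begin{proof}
We argue by induction on $b$. If $(z,p)$ is such a pair, split $\mathcal{B}$ according to whether or not the $p$-adic valuation exceeds that of $z$. The parts have sizes $1\leq b_1\leq b_2$. The pairs which meet both parts involve the prime $p$ and are disjoint, so there are at most $b_1$ of them. Finally, $b_1\log_2b_1+b_2\log_2b_2+b_1\leq b\log_2b$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem \ref{ThmMain}}

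The main step is to show that $\eta$-graphs are sparse.

\begin{lemma}\label{sparse}
Let $k\geq2$ and let $\eta$ be small enough in terms of $k$. An $\eta$-graph with $V$ vertices has $O_k(V^{1+2/k})$ edges.
\end{lemma}

\begin{proof}
Let $L$ be the number of edges. Choose $K$ and $\eta$ so that Lemma \ref{walks} applies, and so that Lemma \ref{cycle} applies with $D=D_k$ for both $m=2$ and $m=2k$.

Consider a subgraph whose edges have a single level and whose minimum degree is $\Delta>c_k$. By Lemma \ref{walks}(ii), at least $(\Delta-c_k)^k$ good walks of length $k$ start at any one of its vertices. By Lemma \ref{walks}(iii) there are at most $c_k^kV$ such walks. Hence $\Delta\leq2c_kV^{1/k}$. Within each level we may therefore delete the vertices one at a time, each having degree at most $2c_kV^{1/k}$ when it is deleted. Orient each edge away from the endpoint deleted first.

We now discard edges three times. First, keep only one of the edges with any given tail and level. Next, keep only the edges whose levels lie in the most popular class modulo $K$. Finally, partition the vertices into sets $A$ and $B$ so that at least a quarter of the remaining edges go from $A$ to $B$, as a random partition does on average, and keep only those. We are left with $\gg_kLV^{-1/k}$ edges, and each vertex of $A$ meets at most one edge of each level.

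Group these edges according to their head and their level. While a group has more than $c_k+1$ edges, Lemma \ref{walks}(ii) allows us to remove from it two distinct edges which form a good walk of length $2$ through their common head. This walk joins two distinct vertices of $A$. If any edges remain at the end, retain one of them as a good walk of length $1$. Altogether we obtain $\gg_kLV^{-1/k}$ edge-disjoint good walks.

Let $\mathcal{H}$ be the graph on the same vertices in which each of these walks becomes an edge between its endpoints, coloured by its level. It has no loops. The colouring is proper at the vertices of $A$ by construction. It is proper at the vertices of $B$ because only one walk of length $1$ was retained from each group.

Suppose that $\mathcal{H}$ has a rainbow cycle of length $2$ or $2k$. Each of its edges is a good walk $\gamma$, say of level $j$ between $u$ and $v$. By Lemma \ref{walks}(i), it provides a curved $X_\gamma\subset E_u\times E_v$ of type $(D_k,D_k\eta^24^j)$, containing the point $(Z_u,Z_v)$ chosen for that level. The levels differ pairwise by at least $K$, and (G2) and (G3) give \eqref{cyclehyp}. This contradicts Lemma \ref{cycle}.

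Two parallel edges would form a rainbow cycle of length $2$, so $\mathcal{H}$ is simple. Lemma \ref{rainbow} now gives $LV^{-1/k}\ll_kV^{1+1/k}$.
\end{proof}

We can now bound $\mathcal{N}(\V)$. Assume that $\eps<1$, take $k\geq10/\eps$, and fix a sufficiently small $\eta$. Call $x\in\Q$ \emph{large} if $\frac32h(x)\geq4\eta^{-2}\log T$. By \eqref{heights} and Lemma \ref{small}, the other values of $x$ contribute $O(T^\eps\#\V)$.

Let $r(x)$ be the number of $f\in\V$ such that $f(x)$ is a square. It remains to bound $S=\sum_xr(x)$, where $x$ runs over an arbitrary finite set of large numbers with $r(x)\geq2$. Such an $x$ is not a root of any element of $\V$. By the hypothesis on $\V$, the polynomials counted by $r(x)$ are therefore pairwise non-proportional. For each of them, choose a point of $E_f(\Q)$ with abscissa $x$, and form $\lfloor r(x)/2\rfloor$ disjoint pairs from these points. This produces at least $S/3$ pairs, and no point of any $E_f$ is used twice.

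Say that two pairs conflict if they contain points $P,P'$ of the same curve $E_f$ with $\hat h(P-P')\leq C_0\log T$. By Lemma \ref{small}, each pair conflicts with $O(T^\eps)$ others. We can thus select $\gg T^{-\eps}S$ pairs with no conflicts. These will be our edges.

An edge with abscissa $x$ receives the level $j$ defined by $4^j\leq\frac32h(x)<4^{j+1}$. Then $\log T\leq\eta^24^j$, and by \eqref{heights} both of its points satisfy $1/2\leq2^{-j}\|P\|\leq3$. Partition the ball of radius $3$ in $E_f(\Q)\otimes\mathbb{R}$ into cells of diameter at most $\eta$. By Lemma \ref{small}, this requires at most
\[(1+12/\eta)^{\operatorname{rank}E_f(\Q)}\ll T^\eps\]
cells. We take as vertices the cells of all the curves $E_f$ with $f\in\V$. An edge of level $j$ with points $P$ and $Q$ joins the cells containing $2^{-j}P$ and $2^{-j}Q$.

Conditions (G1) to (G4) hold, and the number of vertices is $V\ll T^\eps\#\V\ll T^5$. Lemma \ref{sparse} gives
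\[T^{-\eps}S\ll V^{1+2/k}\ll T^{2\eps}\#\V.\]
Since $\eps$ is arbitrary, Theorem \ref{ThmMain} follows. \qed

\subsection{Proof of Theorem \ref{ThmJacobi}}

Put $f_s(x)=x(x-1)(x-s)$. Given an affine rational point of $C_{s,t}$ with $w\neq\pm1$, set $x=(sw^2-t)/(w^2-1)$. Then
\[x-1=\frac{(s-1)w^2-(t-1)}{w^2-1},\qquad x-s=\frac{s-t}{w^2-1},\qquad x-t=w^2(x-s).\]
So $f_s(x)=y^2/(w^2-1)^4$ and $f_t(x)=w^2f_s(x)$ are both squares. If the points at infinity are rational, the same conclusion holds with $x=s$, because $f_s(s)=0$ and $f_t(s)$ is the leading coefficient in \eqref{Jacobi}.

If $x\in\{0,1\}$, then $st$ or $(s-1)(t-1)$ is a square. This accounts for $O(N^{3/2})$ pairs $(s,t)$.

Suppose that $x\notin\{0,1\}$. Theorem \ref{ThmMain}, applied to the set of all $f_s$ with $|s|\leq N$ and $s\neq0,1$, leaves $O(N^{1+\eps})$ possibilities for $(s,x)$. For each of them, the numbers $f_t(x)$ with $|t|\leq N$ form a non-constant arithmetic progression, which becomes integral after multiplication by a square. By \cite{BZ1}, such a progression contains $O(N^{3/5+\eps})$ squares. The total is $O(N^{8/5+2\eps})$. \qed

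\subsection{Proof of Theorem \ref{ThmHumbert}}

Let $\mathcal{Y}(D)$ be the set of $x\in\Q^\times$ such that $1+mx$ is a square for at least four non-zero integers $m$ with $|m|\leq D$. Fix two of these integers, $m_1$ and $m_2$, and apply Theorem \ref{ThmMain} to the polynomials
\[(1+m_1x)(1+m_2x)(1+mx),\qquad|m|\leq D,\quad m\notin\{0,m_1,m_2\}.\]
Summing over $m_1$ and $m_2$, we get
\begin{equation}\label{Y}
\#\mathcal{Y}(D)\ll D^{3+\eps}.
\end{equation}

For $x\in\Q^\times$, let $S(x)$ be the set of integers $n$ with $|n|\leq N$ such that $1+nx$ is a non-zero square. It contains $0$, and $1+nx$ vanishes for at most one $n$. So $x$ contributes at most $(\#S(x))^4$ to $\mathcal{Q}(N)$. Put
\[\mathcal{X}_R=\{x\in\mathcal{Y}(N):R\leq\#S(x)<2R\}.\]
The bound for $\mathcal{Q}(N)$ follows by summing the next estimate over powers of $2$. Its proof passes to subprogressions, as in \cite{BGP,BZ1}.

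\begin{lemma}
For $1\leq R\leq2N+1$, we have $\#\mathcal{X}_R\ll N^{3+2\eps}R^{-4}$.
\end{lemma}

\begin{proof}
By \eqref{Y}, we may assume that $R$ is large. Let $\mathcal{P}$ be the set of primes in $(R/20,R/10]$, and let $\mathcal{Y}=\mathcal{Y}(20N/R)$. Let $\mathcal{A}$ be the set of $z\in\Q^\times$ such that $pz\in\mathcal{Y}$ for at least a quarter of the primes $p\in\mathcal{P}$. Counting the pairs $(z,p)$ gives $\#\mathcal{A}\leq4\#\mathcal{Y}$. Lemma \ref{primes}, applied to $\mathcal{A}\cup\mathcal{Y}$, then gives $\#\mathcal{A}\,\#\mathcal{P}\ll\#\mathcal{Y}\log N$. Hence, by \eqref{Y},
\[\#\mathcal{A}\ll N^{3+2\eps}R^{-4}.\]
It is now enough to prove that $\#\mathcal{X}_R\leq16\#\mathcal{A}$.

Let $x\in\mathcal{X}_R$ and $p\in\mathcal{P}$. Since $4p\leq R/2$, at least half of the $n\in S(x)$ are congruent modulo $p$ to four other elements $n+pm$ of $S(x)$, where $0<|m|\leq2N/p$. In fact the same holds with $|m|\leq N/p$ for at least a fifth of the $n$, by treating the two halves of $[-N,N]$ separately. We avoid this loss by enlarging $\mathcal{Y}$: from the start, we take $\mathcal{Y}=\mathcal{Y}(40N/R)$, which does not affect the bound for $\#\mathcal{A}$. Writing $z=x/(1+nx)$, we have
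\[1+m\,pz=\frac{1+(n+pm)x}{1+nx},\]
so $pz\in\mathcal{Y}$ for at least half of the $n\in S(x)$. Averaging over $p$, we find that $z\in\mathcal{A}$ for at least $R/4$ values of $n\in S(x)$.

Conversely, fix $z$ and consider the pairs $(x,n)$ with $x\in\mathcal{X}_R$, $n\in S(x)$ and $z=x/(1+nx)$. Here $n$ determines $x$. For two such pairs $(x,n)$ and $(x',n')$, we have
\[1+(n'-n)x'=\frac{1+n'x'}{1+nx}.\]
So $n'-n\in S(x')$ if $n$ and $n'$ are both non-negative or both negative. Fixing $(x',n')$ in each of the two cases, we see that there are at most $4R$ pairs. Therefore $\#\mathcal{X}_R\cdot R/4\leq4R\,\#\mathcal{A}$.
\end{proof}

Finally, $H_{\mathbf{n}}$ has a rational point above $x=\infty$ only if all the $n_i$ have the same squarefree part. This happens for $O(N^2)$ vectors $\mathbf{n}$. The second assertion of Theorem \ref{ThmHumbert} thus follows from the first. \qed

\subsection{Proof of Theorem \ref{ThmTwists}}

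We count points on all the twists at once, by a complete $2$-descent and a dyadic subdivision, as Le Boudec \cite{LB} does in genus one. Put $n=2g+2\geq6$ and write
\[v^nF(u/v)=c\,L_1(u,v)\cdots L_n(u,v),\]
where $c\in\Z$ and the $L_i$ are pairwise non-proportional integral linear forms. Let $d$ be counted by $\mathcal{T}_F(X)$, with a solution $x=u/v$ in lowest terms. Write $L_i(u,v)=d_ib_i^2$ with $d_i$ squarefree. Outside a finite set depending on $F$, a prime dividing some $d_i$ divides no other $d_l$, and it divides $d$. Hence $|d_1\cdots d_n|\ll X$.

At the cost of $O((\log X)^n)$ cases, we may renumber the forms and assume that $D_i\leq|d_i|<2D_i$, where
\[1\leq D_1\leq\dots\leq D_n,\qquad D_1\cdots D_n\ll X.\]
Let $\rho$ be the resultant of $L_1$ and $L_2$, and put $\xi=L_2/L_1$. For $i\geq2$ we have $\rho^2L_i/L_1=\ell_i(\xi)$, where the $\ell_i\in\Z[\xi]$ are pairwise non-proportional of degree $1$. The value of $\xi$ at $(u,v)$ determines $x$, and hence $d$.

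Fix $d_1,d_2,d_3$, and let $\V$ consist of the cubics
\[d_1d_2d_3e\,\ell_2\ell_3\ell_i,\qquad i\in\{4,5\},\quad e\text{ squarefree},\quad|e|<2D_5.\]
This set satisfies the hypothesis of Theorem \ref{ThmMain}, with $T\ll X$. Since $\ell_i(\xi)$ is $d_1d_i$ times a square, the cubics with $(i,e)=(4,d_4)$ and $(i,e)=(5,d_5)$ both take square values at $\xi$. So there are $O(X^\eps D_5)$ possibilities for $\xi$.

Summing over $d_1,d_2,d_3$, each case contributes $O(X^\eps D_1D_2D_3D_5)$. As $D_1D_2D_3D_5\leq D_4^2D_6^2$, we have
\[D_1D_2D_3D_5\leq(D_1\cdots D_6)^{2/3}\leq(D_1\cdots D_n)^{4/n}\ll X^{2/(g+1)}.\]
This proves Theorem \ref{ThmTwists}. \qed

\end{document}
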